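\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\Gm}{\mb{G}_m}
\newcommand{\RG}{R\Gamma}
\newcommand{\pD}[1]{{}^{\mathrm p}\!D^{\geq #1}}
\newcommand{\cO}{\mc{O}}
\newcommand{\cL}{\mc{L}}
\newcommand{\cM}{\mc{M}}
\newcommand{\cF}{\mc{F}}
\newcommand{\cG}{\mc{G}}
\newcommand{\cH}{\mc{H}}
\newcommand{\cK}{\mc{K}}
\newcommand{\cC}{\mc{C}}
\newcommand{\cD}{\mc{D}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}
\title{Birch's theorem in function fields with $Rd+3$ variables}
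\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula, with a power saving, on a dense open subset of every non-singular complete intersection of $R$ forms of degree $d$ in $s\geq Rd+3$ variables over $\mb{F}_q[t]$, provided that the characteristic is large in terms of $s$, $d$ and $R$. The Hasse principle and weak approximation follow. The formula can fail when $s=Rd+2$.
\end{abstract}
\maketitle

\section{Introduction}
Birch \cite{birch} proved that a non-singular system of $R$ integral forms of degree $d$ has as many zeros as the circle method predicts, once the number of variables exceeds about $R(R+1)(d-1)2^{d-1}$. Lee \cite{lee} obtained the analogue over $\mb{F}_q[t]$, with the same number of variables, and deduced weak approximation. The conjectures of Manin and Peyre \cite{peyre} suggest that little more than $Rd$ variables should be needed, if one discards an exceptional set. We show that $Rd+3$ variables suffice in large characteristic.

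Let $q$ be a power of a prime $p$, and put $\mb{K}=\mb{F}_q(t)$ and $\wh P=q^P$. Let $F=(F_1,\dots,F_R)$ be forms of degree $d\geq2$ in $x=(x_1,\dots,x_s)$ with coefficients in $\mb{F}_q[t]$. Let $X\subseteq\mb{P}^{s-1}_{\mb K}$ be given by
\[F_1(x)=\dots=F_R(x)=0.\]
We call $F$ and $X$ \emph{non-singular} if $\nabla F$ has rank $R$ at every geometric point of $X$. When $U\subseteq X$ is open and $P\in\mb N$, let $\rho_U(P)$ count the non-zero $x\in\mb{F}_q[t]^s$ of degree less than $P$ which represent a point of $U$.

\begin{thm}\label{thm:main}
Let $s\geq Rd+3$. There are positive numbers $p_0$ and $\delta$, depending only on $s,d,R$, with the following property. If $p\geq p_0$ and $X$ is non-singular, then there is a dense Zariski open set $U\subseteq X$ for which
\[\rho_U(P)=\wh P^{\,s-Rd}\big(\mf S\mc J+O(\wh P^{-\delta})\big).\]
The implied constant depends on $F$ and $q$. The product $\mf S\mc J$ is positive if $X$ has a point over every completion of $\mb K$.
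\end{thm}

Here $\mf S$ and $\mc J$ are the usual singular series and singular integral, written out in \S8. The passage to $U$ is unavoidable: the hypersurface $x_1^d+\dots+x_m^d=x_{m+1}^d+\dots+x_{2m}^d$ contains a linear space with $\wh P^{\,m}$ points, which exceeds the main term when $s=2m<2d$. Nor can $Rd+3$ be replaced by $Rd+2$, since every dense open subset of the quadric $x_1x_2=x_3x_4$ has $\gg P\wh P^{\,2}$ points. We do not compute $p_0$, and we prove nothing in small characteristic.

\begin{thm}\label{thm:wa}
Suppose that $s\geq Rd+3$, that $p\geq p_0$ and that $X$ is non-singular. Then $X(\mb K)$ is dense in $\prod_vX(\mb K_v)$, where $v$ runs over all places of $\mb K$. In particular, $X$ satisfies the Hasse principle.
\end{thm}

When $R=1$, $p>d$ and $q$ is large, Hase-Liu \cite{haseliu} has obtained the asymptotic formula for $s>2d(d-1)$. For Fermat hypersurfaces Sawin \cite{sawin} needs only linearly many variables, though more than $2d$. For systems with coefficients in $\mb F_q$, Browning, Vishe and Yamagishi \cite{bvy} have a bound which is linear in $R$ and exponential in $d$. Square-root cancellation on the minor arcs would handle only $s>2Rd$. For cubic forms, Browning and Vishe \cite{bv} prove weak approximation when $s\geq12$, and Tian \cite{tian} proves the Hasse principle when $s\geq6$. Browning, Glas and Wang \cite{bgw} count the zeros of a sum of six cubes on the assumption of the Ratios Conjecture. The theorems above apply to all non-singular cubic forms in six variables.

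Both theorems follow from an equidistribution statement. For a place $v$, let $\cO_v$ be the ring of integers of $\mb K_v$, with volume $1$, and let $q_v$ be the size of its residue field. When $\Omega_v\subseteq\mb P^{s-1}(\mb K_v)$ is open and closed, put
\[\sigma_v(\Omega_v)=\lim_{m\to\infty}q_v^{Rm}\operatorname{vol}\big\{x\in\cO_v^s:\ |x|_v=1,\ [x]\in\Omega_v,\ |F(x)|_v\leq q_v^{-m}\big\}.\]
We write $\sigma_v$ when $\Omega_v$ is the whole space. Let $\Omega=\prod_v\Omega_v$, where almost every factor is the whole space. Let $N_U(e;\Omega)$ count the points of $U(\mb K)\cap\Omega$ of height $q^e$, that is, those with coprime coordinates of maximal degree $e$.

\begin{thm}\label{thm:equi}
Under the hypotheses of Theorem \ref{thm:main}, one can choose $U$ so that, for every $\Omega$,
\[N_U(e;\Omega)=\frac{q^{s-R}}{q-1}\,q^{(s-Rd)e}\Big(\prod_v\sigma_v(\Omega_v)+O_{F,q,\Omega}(q^{-\delta e})\Big).\]
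\end{thm}

We use no exponential sums. Instead we compute the cohomology of the space of solutions of degree $e$, in degrees up to a constant multiple of $e$. For constant $F$, the solutions with a given leading coefficient form a weighted cone, like the Zastava spaces of \cite{fm}. The formal solutions along a divisor also form a cone. Both are contractible, and they have the same singularities away from a set of high codimension. An induction on the number of common zeros of the coordinates turns these facts into equidistribution.

The singularities are compared through Drinfeld's proof \cite{drinfeld} of the Grinberg--Kazhdan theorem and the Fujiwara--Gabber theorem; \'etale sheaves on arc spaces have been studied in this spirit by Bouthier \cite{bouthier}. Counting points on a complete intersection with a small singular locus goes back to Hooley and Katz \cite{hooley}. Our sieve is a form of Vassiliev's resolution, which was applied to Manin's conjecture in \cite{dltt}. Bounds related to Lemma \ref{lem:dim} appear in \cite{bs} for exponentially many variables, and in \cite{lrt} in characteristic zero.

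The paper is arranged as follows. We set up notation in \S2. In \S3 we choose $U$ and show that few solutions have an unbalanced tangent bundle. Local models for arc spaces are described in \S4. We compare solutions with arcs in \S5 for forms with constant coefficients, and in \S6 in general. In \S7 the singular series is expressed in terms of Frobenius eigenvalues, and the theorems are deduced in \S8. Appendix A collects facts from \'etale cohomology. Appendix B proves the geometric input to \S3.

\section{Jets and arcs}
Throughout, we put
\[n=s-R,\qquad\kappa=R(d-1),\qquad\iota=s-Rd=n-\kappa.\]
Thus $\iota\geq3$ and $n\geq4$. Let $k$ be an algebraic closure of $\mb F_q$. A \emph{variety} is a separated scheme of finite type over $k$. The positive numbers $\delta_0,\delta_1,\dots$ depend only on $s,d,R$.

A non-zero $x\in k[t]^s$ of degree at most $e$ is regarded as a section of $\cO(e)^s$ on $\mb P^1$. Its \emph{content} is the degree of its divisor of common zeros. It is \emph{primitive} if the content is zero.

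Let $S$ be a variety, let $F$ be an $R$-tuple of forms of degree $d$ over $\cO_S[t]$, and let $Q\in\cO_S[t]$ be monic. We write $J_Q=J_Q(F)$ for the $S$-scheme of solutions of $F(x)\equiv0\pmod Q$. The scheme of \emph{arcs along $Q$} is $\cL_Q=\varprojlim_mJ_{Q^m}$. Its $A$-points are the zeros of $F$ over the $Q$-adic completion of $A[t]$. All subsets of $\cL_Q$ that we use are defined at a finite level $J_{Q^m}$. The content of a jet or an arc is the number of common zeros of its coordinates at the roots of $Q$, with multiplicity. Let $J_Q^\times$ be the locus of content zero.

\begin{lem}\label{lem:jets}
Let $f$ be non-singular, with coefficients in $k$.
\begin{enumerate}
\item[(a)] $J_Q^\times(f)$ is smooth over $S$ of relative dimension $n\deg Q$. If $Q\mid Q'\mid Q^m$, then $J^\times_{Q'}(f)\to J_Q^\times(f)$ is a bundle of affine spaces.
\item[(b)] In each fibre of $J_Q(t^Hf)\to S$, the jets of content at least $j$ form a set of dimension at most $n\deg Q-\iota j+RH$.
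\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is Hensel's lemma. At a root of $Q$ of multiplicity $m$, the jets vanishing to order exactly $i$ form a set of dimension at most $s(m-i)-R\max(m-H-di,0)$, by (a). This is at most $nm-\iota i+RH$, and the terms involving $H$ are needed only at $t=0$.
\end{proof}

Suppose that $F$ has degree at most $H$ in $t$, and let $f$ be the coefficient of $t^H$. Given $\xi\in\cO_S^s$ with $f(\xi)=0$, define the $S$-scheme
\[W_e=W_e(F)=\{x=\xi t^e+x_1t^{e-1}+\dots+x_e:\ F(x)=0\}.\]
It maps to $\cL_Q$. We write $W_e|_\Sigma$ for the preimage of a subset $\Sigma$ of $J_Q$ or $\cL_Q$, and similarly for other schemes.

Until \S7 our sheaves are modules over $\Lambda=\mb F_\ell$, for a prime $\ell\neq p$. Functors are derived, Tate twists are ignored, and pull-backs are often left out of the notation. We write $D^{\geq a}$ and $\pD a$ for the ordinary and the perverse truncation conditions. A map is \emph{$a$-connected} if its cone lies in $D^{\geq a}$. For a locally closed inclusion $i:\Sigma\to Z$, we put $\RG_\Sigma(Z,\cK)=\RG(\Sigma,i^!\cK)$. A set or complex is \emph{conical} if it is invariant under multiplication of $x$ by scalars, in the sense of (A4) in Appendix A.

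We say that $Z'\to Z$ has \emph{virtual dimension} $r$ if, locally, $Z'$ is cut out by $m-r$ equations in an open subset of some $\mb A^m_Z$. By (A1), pull-back then sends $\pD a$ to $\pD{a+r}$.

\begin{lem}\label{lem:ci}
If $Q\mid Q'$, then $J_{Q'}\to J_Q$ has virtual dimension $n(\deg Q'-\deg Q)$. If $\deg Q\leq e$, then $W_e\to J_Q$ has virtual dimension $\iota e-RH-n\deg Q$.
\end{lem}
\begin{proof}
The new variables are the coefficients of the quotient of $x$ by $Q$, and the new equations are the coefficients of $F(x)/Q$. In the second case there are $s(e-\deg Q)$ variables and $R(de+H-\deg Q)$ equations. The first case is similar.
\end{proof}

\section{Solutions through a general point}
Let $F$ have coefficients in $k[t]$ of degree at most $H$. If $x$ has degree at most $e$ and $\nabla F(x)$ has rank $R$ over $k(t)$, put
\[T_x=\ker\big(\nabla F(x):\cO(e)^s\to\cO(de+H)^R\big).\]
This bundle has rank $n$ and degree at least $\iota e-RH$. It is a sum of line bundles, whose degrees we call its \emph{slopes}. Let $a(x)$ be the least slope.

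Put $N=(n+1)^2$, and let $E\geq N$. Let $f$ be non-singular over an algebraically closed field, and let $\xi\neq0$ be a zero of $f$. To each solution $x=\xi+x_1u+\dots+x_Eu^E$ of $f(x)=0$ we attach the linear map
\begin{equation}\label{eq:block}
y\mapsto\nabla f(x)y,\qquad \langle u^N,\dots,u^E\rangle^s\to\langle u^N,\dots,u^{dE}\rangle^R.
\end{equation}
We call $\xi$ \emph{$E$-good} for $f$ if, for every $c\geq0$, the $x$ at which the cokernel has dimension at least $c$ form a set of dimension at most $\iota E-c/n$. The empty set has dimension $-\infty$.

\begin{lem}\label{lem:good}
There are $p_0$ and $E_0$, depending only on $s,d,R$, with the following property. For every non-singular $f$ over a field of characteristic at least $p_0$, there are an $E\leq E_0$ and a form $G$ over that field, with $1\leq\deg G\leq E_0$, such that $G$ is not identically zero on $f=0$, and every geometric point with $f=0$ and $G\neq0$ is $E$-good.
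\end{lem}
\begin{proof}
We first show that a generic $\xi$ in characteristic zero is $E$-good for large $E$. Write $x=hx'$, where $x$ has content $j$ and $x'$ is primitive of degree $E-j$. The kernel of \eqref{eq:block} is $H^0(T_{x'}(j-N))$. By Riemann--Roch, the cokernel has dimension $\kappa j+h^1(T_{x'}(j-N))$. Now apply Proposition \ref{prop:zero}. If $a(x')\geq N$, this dimension is at most $nj$, and such $x$ form a set of dimension at most $j+\iota(E-j)\leq\iota E-2j$. If $a(x')<N$, it is at most $n(j+N)$, and such $x$ form a set of dimension at most $\iota E-j-N$. The last bound follows from the preceding one when $j\geq N$, and from part (b) of the proposition when $j<N$.

Being $E$-good is a constructible condition on $(f,\xi)$ over $\mb Z$. Hence the $f$ whose generic zero is $E$-good form a constructible subset of the scheme of non-singular $f$ over $\mb Z$. These subsets, together with the fibres over primes, cover that scheme. Finitely many suffice, because the constructible topology is compact. Noetherian induction then bounds the degree of $G$.
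\end{proof}

Apply this lemma to the forms $F$ of Theorem \ref{thm:main}, and define
\[U=X\setminus\{G=0\},\qquad\delta_0=1/(E_0+1).\]
By constructibility, we may multiply $G$ by a polynomial in $t$ so that it has coefficients in $\mb F_q[t]$ and has the following property. If $\tau\in k$, $F(\tau,\xi)=0$ and $G(\tau,\xi)\neq0$, then $F(\tau,\cdot)$ is non-singular and $\xi$ is $E$-good for it.

\begin{lem}\label{lem:dim}
The $x\in k[t]^s$ of degree at most $e$ with $F(x)=0$ and $G(x)\neq0$ form a set of dimension at most $\iota e+O(1)$. Those with $a(x)\leq\delta_0e$ form a set of dimension at most $(\iota-\delta_0)e+O(1)$. The same holds with the constant forms $F(\tau,\cdot),G(\tau,\cdot)$ in place of $F,G$, and then the implied constants depend only on $s,d,R$.
\end{lem}
\begin{proof}
We begin with the second assertion. Put $r=\lfloor e/(E+1)\rfloor+1$, so that $r\geq\delta_0e$. Let $V$ be an irreducible locally closed set of solutions with $G(x)\neq0$ and $a(x)\leq r$. Choose a point of $V$, and distinct $\tau_1,\dots,\tau_r$ at which $G(x)$ does not vanish. On fixing the values $x(\tau_i)=\xi_i$, we obtain $V'\subseteq V$ with $\dim V'\geq\dim V-nr$.

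Put $\Pi=\prod_i(t-\tau_i)$, and expand $x=\sum_{j=0}^Ex_j\Pi^j$ with $\deg x_j<r$. Use the $x_j(\tau_i)$ as coordinates, with weight $j$. Carries move only towards higher digits. Hence the $m$-th digit of $F(x)$, evaluated at $\tau_i$, has weight at most $m$, and its part of weight $m$ is the coefficient of $u^m$ in
\[F(\tau_i,x^{(i)}),\qquad\text{where }x^{(i)}=\sum_jx_j(\tau_i)u^j.\]
Let $V''$ be the limit of $V'$ as the coordinates of weight $j$ are scaled by $\lambda^j$ and $\lambda\to0$. Then $\dim V''=\dim V'$, and on $V''$ each $x^{(i)}$ is a zero of $F(\tau_i,\cdot)$ with constant term $\xi_i$.

Consider the linear map sending $y=\sum_{j=N}^Ey_j\Pi^j$ to the digits of $\nabla F(x)y$ in positions $N,\dots,dE$. The dimensions of its source and target differ by $r(\iota E+n-nN)$. On $V'$ its kernel contains $H^0(T_x(-Nr))$. Since $a(x)\leq r$, this space has dimension at least $\iota e-nNr+(N-1)r-O(1)$. The cokernel therefore has dimension at least
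\[(N-1-n)r-O(1)=n(n+1)r-O(1).\]
After rows and columns are rescaled, the map tends to the direct sum of the maps \eqref{eq:block} attached to the $x^{(i)}$. Its rank cannot increase in the limit. As every $\xi_i$ is $E$-good, we find that $\dim V''\leq\iota Er-(n+1)r+O(1)$. Thus $\dim V\leq\iota e-r+O(1)$, as required.

If $x$ is primitive, then the cokernel of $\nabla F(x)$ has bounded length, by non-singularity and the Nullstellensatz. If also $a(x)\geq0$, then the tangent space $H^0(T_x)$ has dimension $\iota e+O(1)$. So the primitive solutions have dimension at most $\iota e+O(1)$, and those of content $j$ have dimension at most $j+\iota(e-j)+O(1)$. The same proof applies to constant forms, with $H=0$.
\end{proof}

\section{Local structure of arc spaces}
Let $S,F,Q$ be as in \S2. Choose linear coordinates $x=(y,z)$ over $k$, with $y\in\mb A^n$ and $z\in\mb A^R$. Put $C=\partial F/\partial z$ and $\Delta=\det C$, and let $C^*$ be the adjugate of $C$. Fix $\nu\geq0$.

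Let $\cM_Q$ be the scheme of pairs $(g,x)$, where $g$ is monic of degree $\nu$, and $x$ is an arc along $gQ$ for which $\Delta(x)$ is $g$ times a unit. Following Drinfeld, let $Y$ be the variety of pairs $(g,\bar x)$, where $g$ is as before and $\bar x=(\bar y,\bar z)$ is a polynomial vector such that
\begin{gather*}
\deg\bar y<\deg g^3Q,\qquad\deg\bar z<\deg g^2Q,\\
g\mid\Delta(\bar x),\qquad(\Delta(\bar x)/g,\,gQ)=1,\qquad g^3Q\mid C^*(\bar x)F(\bar x).
\end{gather*}

\begin{lem}\label{lem:Y}
Truncation identifies $\cM_Q$ with $Y\times\mb A^\infty$. Pull-back along the resulting map $Y\to J_Q$ sends $\pD a$ to $\pD{a+(3n-1)\nu}$, also after base change to a locally closed subset of $J_Q$.
\end{lem}
\begin{proof}
Write $x=\bar x+(g^3Qy_1,g^2Qz_1)$. Expand $F(x)$ and multiply by $C^*(\bar x)$, which is injective. We find that $F(x)=0$ if and only if $g^3Q\mid C^*(\bar x)F(\bar x)$ and $z_1$ satisfies an equation
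\[(\Delta(\bar x)/g)\,z_1=P_1(y_1)+gQ\,P_2(y_1,z_1),\]
where $P_1,P_2$ are polynomial vectors. For each $y_1$ this has a unique $gQ$-adic solution. This proves the first assertion.

Let $Y'$ be the variety of pairs $(g,x\bmod g^3Q)$ with $g^3Q\mid F(x)$ and with the same conditions on $\Delta(x)$. It has virtual dimension $3n\nu$ over $J_Q$. Its fibre over a point of $Y$ consists of the $z_1\bmod g$ with $F(\bar x)+g^2QC(\bar x)z_1\equiv0\pmod{g^3Q}$. The first assertion supplies a solution. The kernel of $C$ modulo $g$ is isomorphic, through $gC^{-1}$, to the cokernel of $C$ on the completion. This cokernel is locally free of rank $\nu$ over the base, since $C$ is injective on every fibre. Hence $Y'$ is a vector bundle of rank $\nu$ over $Y$, and (A1) gives the second assertion.
\end{proof}

Let $\cL_Q^\nu\subseteq\cL_Q$ be the set where $\Delta(x)$ has exactly $\nu$ zeros at the roots of $Q$.

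\begin{lem}\label{lem:formal}
The map $\cM_Q\to\cL_Q$ is an isomorphism over $\cL^\nu_Q$, and pull-back along it commutes with $i^!$ for every locally closed subset of $\cL_Q^\nu$. If $F$ has coefficients in $k[t]$, then this pull-back commutes with $i^!$ and $i_*$ for every locally closed subset of $\cL_Q$.
\end{lem}
\begin{proof}
Give $\cL_Q^\nu$ the structure of the flattening stratum on which $A[t]/(Q^{\nu+1},\Delta(x))$ is locally free of rank $\nu$. It is locally defined by finitely many equations. On it, $\Delta(x)$ is a unit times a monic polynomial $g_0$ of degree $\nu$ dividing a power of $Q$.

Suppose that an $A$-point $x$ of $\cL_Q$ lies in $\cL_Q^\nu$ modulo a nilpotent ideal $I$. By Weierstrass preparation, $g_0$ has a unique monic lift $g$ such that $\Delta(x)$ is $g$ times a unit. As $g$ divides a power of $Q$, the completions along $Q$ and $gQ$ agree, so $(g,x)\in\cM_Q(A)$. Conversely, for any point of $\cM_Q(A)$ above $x$ we have $g_0\mid g$ modulo $I$. Hence $g$ lifts $g_0$, and the point is the one just constructed. Thus $\cM_Q\to\cL_Q$ is an isomorphism over every infinitesimal neighbourhood of $\cL_Q^\nu$, and (A3) applies.

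Suppose that $F$ has coefficients in $k[t]$. The image of $\cM_Q$ is covered by the sets $\cL_Q^{\mu}$ with $\mu\leq\nu$. Near a point above $\cL_Q^{\mu}$ we can \'etale-locally factor $g=g_1g_2$, with $\deg g_1=\mu$ and $(g_2,g_1Q)=1$. This identifies $\cM_Q$, \'etale-locally, with the product over $k$ of the scheme $\cM_Q$ formed with $\mu$ and a scheme of arcs along $g_2$. By the first part and (A2), pull-back commutes with $i^!$ for subsets of every $\cL_Q^\mu$. A complex vanishes if its $!$-restrictions to the members of a finite stratification vanish, so the assertions for general $i^!$ and $i_*$ follow.
\end{proof}

In the next lemma, $Y_1$ is formed with $Q$, and $Y_2$ with $1$ in place of $Q$. They may use different coordinates, with determinants $\Delta_1$ and $\Delta_2$.

\begin{lem}\label{lem:smooth}
Let $x\in W_e(k)$, and let $g_i$ be a monic divisor of $\Delta_i(x)$ for $i=1,2$. Suppose that
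\[(\Delta_1(x)/g_1,\,g_1Q)=(\Delta_2(x)/g_2,\,g_2)=(g_2,\,g_1Q)=1.\]
Put $M=g_1^3g_2^3Q$. Suppose that $\nabla F(x)$ is surjective on $\mb P^1$ away from the roots of $M$, and that $\min(e,a(x))\geq\deg M$. Then $g_1,g_2$ extend to an \'etale neighbourhood of $x$, and the induced map to $Y_1\times_SY_2$ is smooth at $x$.
\end{lem}
\begin{proof}
Coprime factorisations extend \'etale-locally. For smoothness, let $A'\to A$ be a surjection of Artinian local $k$-algebras whose kernel $I$ is killed by the maximal ideal. Suppose that we have a deformation of $x$ over $A$ and a lift to $A'$ of its image. By Lemma \ref{lem:Y}, this lift comes from an arc $\hat x$ along $M$ over $A'$ which lifts the deformation. Choose a polynomial lift $\tilde x\equiv\hat x\pmod M$ with the correct leading term.

Then $F(\tilde x)\in I\otimes H^0(\cO(de+H-1))^R$. It lies everywhere locally in $I$ tensored with the image of
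\[\nabla F(x):M\cdot\cO(e-1-\deg M)^s\to\cO(de+H-1)^R,\]
because at the roots of $M$ it equals $\nabla F(x)(\tilde x-\hat x)$. The kernel of this map is $T_x(-1-\deg M)$, whose $H^1$ vanishes. So we can correct $\tilde x$ by a multiple of $M$ with coefficients in $I$ to obtain a solution.
\end{proof}

We now describe the subsets to which these lemmas will be applied. Suppose that $F=t^Hf$ over a closed subvariety $S'\subseteq S$, where $f$ is non-singular over $k$. If $H>0$, suppose that $t\mid Q$ over $S'$. Assume that $\xi$ is nowhere zero, and let $T\in\cO_S[t]$ be monic. The monic $h$ of degree $j$ with $T\mid h\mid(QT)^j$ form a finite $S'$-scheme $S'_j$.

A \emph{stratum of content $j$} is a set $\Theta\subseteq\cL_{QT}$ of the following kind. It consists of the arcs $hx'$ for which $(h,x'\bmod QT)$ lies in a given conical locally closed subset of $J^\times_{QT}(f)$ over $S'_j$. We require that, in some fixed coordinates, $\det(\partial f/\partial z)(x')$ be coprime to $QT$ on this subset. This can always be achieved by a finite stratification, since it is an open condition and holds at any given point in general coordinates. On $\Theta$ we put
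\begin{equation}\label{eq:nu}
g=t^{RH}h^\kappa,\qquad\nu=RH+\kappa j,\qquad Q'=g^3Q/h.
\end{equation}
Let $\Theta'$ be the image of $\Theta$ in $J^\times_{Q'}(f)$ over $S'_j$. Ignoring nilpotents, we have
\[W_e(F)|_\Theta=W_{e-j}(f)|_{\Theta'}.\]

\begin{lem}\label{lem:strata}
Form $Y$ with $Q$ and $\nu$. Then $\Theta'$ is identified with a locally closed subset of $Y$. Let $\cK$ and $\cK_Y$ be complexes on $\cL_{QT}$ and $Y$ with the same pull-back to $\cM_{QT}$, and let $\cG$ be the $!$-restriction of $\cK_Y$ to $\Theta'$.
\begin{enumerate}
\item[(a)] The $!$-restriction of $\cK$ to $\Theta$ is the pull-back of $\cG$. Hence $\RG_\Theta(\cL_{QT},\cK)=\RG(\Theta',\cG)$.
\item[(b)] Let $x=hx'\in W_e|_\Theta$ have content $c$, with $\min(e,a(x))\geq\deg Q+3RH+3\kappa c$. Suppose that $x'$ is primitive, or that $F=f$ on all of $S$. Then the base change map $\cG\to i^!(\cK|_{W_e})$ on $W_e|_\Theta$ is an isomorphism at $x$. In the first case an \'etale neighbourhood of $x$ in $W_e$ is smooth over $Y$.
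\end{enumerate}
\end{lem}
\begin{proof}
The set $\Theta$ lies in $\cL^\nu_{QT}$, and so lifts to $\cM_{QT}$. The map $\cM_{QT}\to\cM_Q$ is an isomorphism over every infinitesimal neighbourhood of the subscheme $T\mid g$. We may thus regard $\Theta$ as a subset of $\cM_Q=Y\times\mb A^\infty$. It is a union of fibres over $Y$, because $hQT\mid g^2Q$. By Hensel's lemma, $x'$ is determined by $x'\bmod QT$ and its $y$-coordinate. Varying $y_1$ changes $x'$ only by multiples of $Q'$, so the fibres of $\Theta\to Y$ and of $\Theta\to\Theta'$ coincide. This identifies $\Theta'$ with a subset of $Y$. Part (a) follows from Lemma \ref{lem:formal}, (A3) and (A2).

For (b), apply Lemma \ref{lem:smooth} with $g_1=g$ and $g_2=\gcd(x')^\kappa$, using general coordinates for $Y_2$. If $x'$ is primitive, then $Y_2=S$. If $F=f$, then $Y_2$ is the product of $S$ with a variety. In either case (A2) shows that pull-back from $Y$ to the \'etale neighbourhood of $x$ commutes with $i^!$. The map factors through $\cM_{QT}$, so (b) follows from (a).
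\end{proof}

\section{Forms with constant coefficients}
In this section and the next, $f$ is a non-singular fibre $F(\tau,\cdot)$ of the forms in Theorem \ref{thm:main}, and $\xi$ takes values in the set where $f=0$ and $G(\tau,\cdot)\neq0$. Implied constants depend only on $s,d,R$, and $e$ is large in terms of these. Lemma \ref{lem:dim} applies to the fibres of $W_e(f)\to S$. In this section all schemes are formed with $f$.

\begin{prop}\label{prop:const}
There is a $\delta_1>0$ with the following property. Suppose that $\dim S+\deg Q\leq\delta_1e$. Let $\Sigma\subseteq J_Q^\times$ be conical and locally closed, and let $\cG\in D^{\geq0}$ be a conical constructible complex on $\Sigma$. Then
\[\RG(\Sigma,\cG)\to\RG(W_e|_\Sigma,\cG)\]
is $\delta_1e$-connected.
\end{prop}
\begin{proof}
Write $\cD_e(\cG)$ for the cone, and put $K=\lfloor\delta_0e/(12\kappa+2)\rfloor$. We prove the following claim for $0\leq m\leq2K$, by descending induction on $m$. For all $S,Q,\Sigma$, all integers $a,\sigma$, and all conical constructible $\cG$ with
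\[\dim S\leq\sigma,\qquad\deg Q\leq K+3\kappa m,\qquad\cG\in\pD{a+\sigma+n\deg Q},\]
we have
\begin{equation}\label{eq:claim}
\cD_{e-m}(\cG)\in D^{\geq a+K-m-1}.
\end{equation}
The proposition follows on taking $m=0$, $\sigma=\dim S$ and $a=-\sigma-n\deg Q$. Since $\cG\in D^{\geq a}$ by Lemma \ref{lem:jets}(a), the claim is trivial for $m\geq K$. Suppose then that $m<K$, and put $e'=e-m$.

Work over $S\times\mb A^1$, with $\lambda$ the new coordinate, and put $Q_\lambda(t)=\lambda^{\deg Q}Q(t/\lambda)$. The map $x\mapsto\lambda^{e'}x(t/\lambda)$ embeds $\Gm\times\Sigma$ in $J=J_{Q_\lambda}$. Let $\cF$ be the direct image of $\Lambda\boxtimes\cG$ under this embedding. Then
\begin{equation}\label{eq:F}
\cF\in\pD{a+\sigma+1+n\deg Q}.
\end{equation}
Scalar multiplication contracts every $J_{Q_\lambda^i}$ onto $x=0$. Hence (A4) gives $\RG(J,\cF)=\RG(\cL_{Q_\lambda},\cF)$. The action $\mu\cdot(\lambda,x)=(\mu\lambda,\mu^{e'}x(t/\mu))$ contracts both $J$ and $W_{e'}\times\mb A^1$ onto $S$. So $\RG(J,\cF)=\RG(W_{e'}\times\mb A^1,\cF)$ as well. It follows that
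\begin{equation}\label{eq:total}
\RG(\cL_{Q_\lambda},\cF)\to\RG(W_{e'}\times\mb A^1,\cF)
\end{equation}
is an isomorphism.

The complex $\cF$ is supported on the closure of $\Gm\times\Sigma$. The open part of this closure contributes $\RG(\Gm,\Lambda)\otimes\cD_{e'}(\cG)$ to the cone of \eqref{eq:total}. It therefore suffices to show that the map with supports in the boundary is $(a+K-m)$-connected. We divide the boundary into the set of arcs of content greater than $K$ and finitely many strata of content $j\leq K$, with $H=0$ and $T=1$.

For the first set, use \eqref{eq:F} and Lemma \ref{lem:ci}. On $J_{Q_\lambda^i}$ with $i>K$, Lemma \ref{lem:jets}(b) shows that the local cohomology lies in $D^{\geq a+\iota K}$. The same then holds in the limit. In $W_{e'}\times\mb A^1$ the preimage of the set has dimension at most $\sigma+\iota(e'-K)+O(1)$. So there the local cohomology lies in $D^{\geq a+\iota K-O(1)}$. Both bounds are acceptable.

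Let $\Theta$ be a stratum of content $j$, and let $\cG'$ be the conical complex on $\Theta'$ obtained from $\cF$ in Lemma \ref{lem:strata}. By Lemma \ref{lem:Y} and \eqref{eq:nu},
\[\cG'\in\pD{a+\sigma+1+n\deg Q+(3n-1)\kappa j}=\pD{(a+\iota j)+(\sigma+1)+n\deg Q'}.\]
The base of $\Theta'$ has dimension at most $\sigma+1$, and $\deg Q'\leq K+3\kappa(m+j)$. When $j\geq1$, the inductive hypothesis therefore gives
\[\cD_{e'-j}(\cG')\in D^{\geq a+K-m-1+(\iota-1)j},\]
which is acceptable. When $j=0$ we have $\cG'=0$, since a direct image has zero $!$-restriction to the boundary.

It remains to consider the cone of $\cG'\to i^!\cF$ on $W_{e'-j}|_{\Theta'}$. Both complexes lie in $\pD{a+\sigma+1+\iota e'}$, by Lemma \ref{lem:ci}. We have $\deg Q+3\kappa K\leq(6\kappa+1)K\leq\delta_0e'$. By Lemma \ref{lem:strata}(b), the cone is thus supported on the $x$ which have content greater than $K$ or satisfy $a(x)\leq\delta_0e'$. Lemma \ref{lem:dim} bounds the dimension of this set by $\sigma+\iota e'-2K+O(1)$. So the cone lies in $D^{\geq a+2K-O(1)}$. This proves \eqref{eq:claim}.
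\end{proof}

\begin{cor}\label{cor:const}
Let $\Sigma,\cG$ be as above. Let $\tau_1,\dots,\tau_i$ be functions on $S$ which are everywhere distinct and avoid the roots of $Q$, and put $T=\prod(t-\tau_\alpha)$. If $\dim S+\deg Q+i\leq\delta_1e$, then
\[\RG_{T\mid x}(\Sigma\times_S\cL_T,\cG)\to\RG_{T\mid x}(W_e|_\Sigma,\cG)\]
is $\delta_1e$-connected.
\end{cor}
\begin{proof}
By (A5), we may replace the support condition by the open condition that $x(\tau_\alpha)\neq0$ for all $\alpha$ in a given set $I$. The factors $\cL_{t-\tau_\alpha}$ with $\alpha\notin I$ can be omitted, by (A4). The others can be replaced by $J^\times_{t-\tau_\alpha}$, by Lemma \ref{lem:jets}(a). Now apply the proposition with $Q\prod_{\alpha\in I}(t-\tau_\alpha)$.
\end{proof}

\section{Forms with variable coefficients}
Let $F$ now be any $R$-tuple of forms of degree $d$ over $k[t]$, of degree at most $H$ in $t$, whose coefficient of $t^H$ is the system $f$ of \S5. We degenerate $F$ to $t^Hf$. The singularities at common zeros of $x$ change in this degeneration, and a second induction is needed to show that the changes cancel.

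\begin{prop}\label{prop:var}
There is a $\delta_2>0$ with the following property. Suppose that $\deg Q\geq1$ and that $b=\dim S+\deg Q+H$ is at most $\delta_2e$. Let $\Sigma\subseteq J_Q(F)$ be conical and locally closed. Then
\[\RG(\cL_Q|_\Sigma,\Lambda)\to\RG(W_e|_\Sigma,\Lambda)\]
is $\delta_2e$-connected.
\end{prop}
\begin{proof}
Put $K=\lfloor\varepsilon e\rfloor$, where $\varepsilon$ is small in terms of $\delta_0,\delta_1$, and take $\delta_2$ small in terms of $\varepsilon$. Define $Q_\lambda$ as before, and put $F_\lambda(t,x)=\lambda^HF(t/\lambda,x)$, so that $F_0=t^Hf$.

For $l\geq0$, let $S_l\subseteq S\times\mb A^1\times\mb A^l$ be the open set on which the last coordinates $\tau_1,\dots,\tau_l$ are distinct, are not roots of $Q_\lambda$, and give non-singular fibres of $F_\lambda$. Put $T=\prod(t-\tau_\alpha)$, and form $\cL^{(l)}=\cL_{Q_\lambda T}(F_\lambda)$ and $W^{(l)}=W_e(F_\lambda)$ over $S_l$.

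Over $\lambda\neq0$, the substitution $x\mapsto\lambda^ex(t/\lambda)$ trivialises the family. It embeds $\Gm\times\Sigma$ in $J_{Q_\lambda}$. On any scheme $Z$ over $J_{Q_\lambda}$ we define a complex $\cK_Z$ in two steps. Take the direct image of $\Lambda$ from the preimage of $\Gm\times\Sigma$ to the open set $\lambda\neq0$, and then extend by zero to $Z$. For $Z'\to Z$ there is a natural map $\cK_Z|_{Z'}\to\cK_{Z'}$. By (A2), it is an isomorphism for smooth maps and their limits, and for $\cL^{(l+i)}\to\cL^{(l)}$. By the second part of Lemma \ref{lem:formal}, it is also an isomorphism for the maps $\cM\to\cL$. We usually omit the subscript.

By (A4), we have $\RG(W^{(0)},\cK)=0$. The action $(\mu\lambda,\mu^Mx(t/\mu))$, with $M$ large, contracts $J_{Q_\lambda^m}$ into $\lambda=0$. It preserves $\cK$ because $\Sigma$ is conical. Passing to the limit, we get $\RG(\cL^{(0)},\cK)=0$. For a locally closed $\Theta\subseteq\cL^{(l)}$ on which $\lambda=0$, write
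\[\cD(\Theta)=\operatorname{cone}\big(\RG_\Theta(\cL^{(l)},\cK)\to\RG_\Theta(W^{(l)},\cK)\big).\]
When $l=0$, the complex $\cD(\{\lambda=0\})[1]$ is thus $\RG(\Gm,\Lambda)$ tensored with the cone in the proposition.

We claim that there is a constant $c$ such that
\begin{equation}\label{eq:claim2}
\cD(\Theta)\in D^{\geq K+3l-cb}
\end{equation}
for $l\leq K$, both when $\Theta$ consists of arcs of content greater than $2K$, and when $\Theta$ is a stratum of content $j\leq2K$ over $\lambda=0$. The case $l=0$ gives the proposition. For the first kind of $\Theta$ we argue as in \S5. Lemmas \ref{lem:jets}(b), \ref{lem:ci} and \ref{lem:dim} show that both local cohomology complexes lie in $D^{\geq2\iota K-O(b)}$, which is enough.

Now let $\Theta$ be a stratum of content $j$. Then $j\geq l$, since $T\mid h$. Let $\cG$ be the complex on $\Theta'$ given by Lemma \ref{lem:strata}. It is conical and lies in $D^{\geq0}$. Put $Z=W^{(l)}|_\Theta=W_{e-j}(f)|_{\Theta'}$, and let $\cC$ be the cone of $\cG\to i^!\cK$ on $Z$.

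If $Y$ is formed over $S_0$, then $\cK_Y\in\pD{(3n-1)\nu}$ by Lemma \ref{lem:Y} and (A1). The map $\pi:\Theta'\to Y$ is quasi-finite, because the $\tau_\alpha$ are roots of $g$. Also $\cG=\pi^!\cK_Y[-2l]$, because $S_l\to S_0$ is smooth of relative dimension $l$. Hence
\[\cG\in\pD{(3n-1)\nu+2l}\subseteq\pD{n\deg Q'+\iota j+2l-O(b)}.\]
The map $Z\to W^{(0)}$ is quasi-finite for the same reason. With Lemma \ref{lem:ci}, we find that on $Z$,
\begin{equation}\label{eq:perv}
\cG,\ i^!\cK,\ \cC\ \in\pD{\iota e+2l-O(b)}.
\end{equation}
We have $\dim\Theta'\leq n\deg Q'+l+b$ and $\dim Z\leq\iota(e-j)+l+O(b)$. It follows that
\[\cD(\Theta)\in D^{\geq\iota j+l-O(b)}\subseteq D^{\geq j+3l-O(b)}.\]
This proves \eqref{eq:claim2} for $j\geq K$. For $j<K$ we use descending induction on $j$.

The base of $\Theta'$ has dimension $O(K)$, and $\deg Q'=O(K)$. By Proposition \ref{prop:const}, the map $\RG(\Theta',\cG)\to\RG(Z,\cG)$ is $\frac12\delta_1e$-connected. So it suffices to prove \eqref{eq:claim2} for $\RG(Z,\cC)$. We apply Lemma \ref{lem:sieve} to the finite $Z$-scheme of common zeros of $x'$. On the open set where $x'$ is primitive, Lemma \ref{lem:strata}(b) shows that $\cC$ is supported where $a(x)\leq\delta_0e$. There it lies in $D^{\geq\delta_0e-O(K)}$, by \eqref{eq:perv} and Lemma \ref{lem:dim}. It remains to show, for $i\geq1$, that
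\begin{equation}\label{eq:Zi}
\RG(Z_i,\pi_i^!\cC)\in D^{\geq K+3l+i-cb},
\end{equation}
where $\pi_i:Z_i\to Z$ classifies $i$ distinct common zeros of $x'$.

We have $\dim Z_i\leq\iota(e-j-i)+l+i+O(b)$. By \eqref{eq:perv}, the complex in \eqref{eq:Zi} lies in $D^{\geq4l+2i-O(b)}$. This suffices if $l+i>K$. Suppose that $l+i\leq K$. Let $T'$ be the monic polynomial with the $i$ new points as roots. Let $\Theta^+\subseteq\cL^{(l+i)}$ be the set of arcs which lie above $\Theta$ and are divisible by $T'$. Over $S_{l+i}$ there is a commutative square
\[
\begin{array}{ccc}
\RG_{T'\mid x}(\Theta\times\cL_{T'},\cG)&\longrightarrow&\RG_{\Theta^+}(\cL^{(l+i)},\cK)\\[3pt]
\big\downarrow&&\big\downarrow\\[3pt]
\RG_{T'\mid x}(Z\times_{S_l}S_{l+i},\cG)&\longrightarrow&\RG_{\Theta^+}(W^{(l+i)},\cK).
\end{array}
\]
The cone of the lower map is $\RG(Z_i,\pi_i^!\cC)[-2i]$. The left map is $\frac12\delta_1e$-connected, by Corollary \ref{cor:const}.

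The upper map is an isomorphism. Indeed, by (A5) we may replace the condition $T'\mid x$ by the non-vanishing of $x$ at some of the new points. The arc spaces at the other new points can then be omitted on both sides, by (A4). The remaining factors are limits of smooth schemes over $S_l$, so (A2) applies.

Finally, $\Theta^+$ is stratified by strata of content at least $j+i$ and a set of arcs of content greater than $2K$. By induction, the cone of the right map lies in $D^{\geq K+3(l+i)-cb}$. This gives \eqref{eq:Zi} with the same $c$, and completes the proof.
\end{proof}

\section{Singular series}
We return to the forms $F$ of Theorem \ref{thm:main}, and use coefficients in $\mb Q_\ell$. Let $D$ be an effective divisor on $\mb P^1_{\mb F_q}$ which contains $\infty$ and every place where the fibre of $F$ is singular. Put $C_0=\mb P^1\setminus D$. Implied constants may now depend on $F$, $q$ and $D$. For a complex $M$ with an action of the geometric Frobenius, write
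\[\chi(M)=\sum_i(-1)^i\operatorname{tr}(\Fr^{-1}\mid H^i(M)).\]

For $\tau\in C_0$, let $\wh X_\tau$ be the affine cone $F(\tau,x)=0$, and put $\cH_\tau=\RG_{\{0\}}(\wh X_\tau,\mb Q_\ell)$. The punctured cones form a $\Gm$-bundle over a smooth projective family. So the $\cH_\tau$ form a complex $\cH$ on $C_0$ with lisse cohomology, whose total rank $B$ depends only on $s,d,R$. We have $\cH_\tau\in D^{\geq n}$ by (A1). For $i\geq n$ the group $H^i(\cH_\tau)=H^{i-1}(\wh X_\tau\setminus0)$ has weights at least $i-1$, by \cite{weil2}. For a place $v\nmid D$, Poincar\'e duality and the trace formula give
\[\chi(\cH_v)=1-q_v^{-n}\#(\wh X_v\setminus0)(\mb F_{q_v})=1-\sigma_v.\]
Thus $\sigma_v=1+O(q_v^{-3/2})$. Also $\sigma_v>0$ by the Chevalley--Warning theorem. Hence $\prod_{v\nmid D}\sigma_v$ converges to a positive number.

Let $\Conf_j$ be the space of $j$-element subsets of $C_0$. Taking cohomology over $k$, define
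\[M_j=\RG(\Gm,\mb Q_\ell)\otimes\RG(\Conf_j,\cH^{\boxtimes j}\otimes\sgn)(j)[3j].\]
Then $H^i(M_j)$ has weights at least $i$. It vanishes for $i<(n-3)j$, and so for $i<j$. Let $m(\gamma)$ be the alternating sum of the multiplicities of $\gamma$ as an eigenvalue of Frobenius on all the $H^i(M_j)$. This is a finite sum.

\begin{lem}\label{lem:series}
If $q>(2B)^4$, then $\sum_\gamma|m(\gamma)|\,|\gamma|^{-1/2}$ converges, and
\[\sum_\gamma m(\gamma)\gamma^{-1}=(1-q^{-1})\prod_{v\nmid D}\sigma_v.\]
\end{lem}
\begin{proof}
Duality and the trace formula on $\Conf_j$ give
\begin{equation}\label{eq:euler}
\sum_j\chi(M_j)z^j=(1-q^{-1})\prod_{v\nmid D}\big(1-\chi(\cH_v)z^{\deg v}\big).
\end{equation}
Let $\mathrm{Lie}_r$ be the part of degree $r$ of the free Lie superalgebra on the cohomology of $\cH$. The Poincar\'e--Birkhoff--Witt theorem gives
\[1-\chi(\cH_v)z=\prod_{r\geq1}\operatorname{sdet}(1-z^r\Fr_v^{-1}\mid\mathrm{Lie}_r).\]
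The sheaf $\mathrm{Lie}_r$ is a summand of an $r$-th tensor power, so its rank and Swan conductors are $O(B^r)$. By the Grothendieck--Ogg--Shafarevich formula, its contribution to \eqref{eq:euler} is a product of $O(B^r)$ factors $(1-\alpha z^r)^{\pm1}$. The same identities hold over every extension $\mb F_{q^h}$, with $\alpha^h$ in place of $\alpha$.

For any constant $c$, the product $\prod_r(1-z^r)^{-cB^r}$ converges at $z=1/(2B)$. Hence only $O((2B)^j)$ eigenvalues of $M_j$ survive cancellation between even and odd degrees. Each has absolute value at least $q^{j/2}$. This gives the convergence, and we may then put $z=1$ in \eqref{eq:euler}.
\end{proof}

\section{Conclusion}
Regard $x$ and $F(x)$ as sections of $\cO(e)^s$ and $\cO(de+H)^R$, so that the local equations at $\infty$ are $t^{-H}F$. For a primitive solution $b_v\in\cO_v^s$, let $m_v$ be the least valuation of a maximal minor of the Jacobian matrix of the local equations at $b_v$. It is bounded, by compactness. Choose $D$ as in \S7, so large that $\Omega$ is defined modulo $D$ and that $r_v=\operatorname{ord}_vD$ exceeds all values of $m_v$ for $v\mid D$. Fix primitive local solutions $b=(b_v)_{v\mid D}$.

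Let $C_v$ be a submatrix attaining $m_v$, and let $\varpi_v$ be a uniformiser. On the class $x=b_v+\varpi_v^{r_v}y$, the equations $\varpi_v^{-r_v}C_v^{-1}F(x)=0$ are integral in $y$, and reduce to $R$ independent linear equations. So the arcs in this class form an infinite-dimensional affine space. The contribution $\sigma_v(b)$ of the class to $\sigma_v$ is $q_v^{m_v-nr_v}$, with a further factor $q^{-RH}$ when $v=\infty$.

Let $V$ be the $\mb F_q$-scheme of pairs $(c,x)$ with
\[c\in\Gm,\qquad\deg x\leq e,\qquad x\equiv cb\ (\mathrm{mod}\ D),\qquad F(x)=0,\qquad G(x)\neq0.\]
Let $V'\subseteq V$ be the open set where $x$ is primitive. The congruence forces $F(x)$ into $\varpi_v^{r_v}C_v\cO_v^R$ at each $v\mid D$. For large $e$, it follows that $V$ has virtual dimension
\[A=1+s(e+1)-R(de+H+1)-n\deg D+\sum_{v\mid D}m_v\deg v.\]
Thus
\begin{equation}\label{eq:A}
q^{A-1}=q^{\iota e+n}\prod_{v\mid D}\sigma_v(b).
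\end{equation}
At a point of $V'$, the derivative of these equations in the directions divisible by $D$ is a surjection of sheaves with kernel $T_x(-D)$. So $V'$ is smooth of dimension $A$ wherever $a(x)\geq\deg D$. By Lemma \ref{lem:dim}, the remaining points form a set of dimension at most $A-\delta_0e+O(1)$.

Apply Lemma \ref{lem:sieve} to the finite $V$-scheme of common zeros of $x$. This filters $\RG(V'_k,\mb Q_\ell)$, with graded pieces
\[N_j=\RG_{T\mid x}\big((V\times\Conf_j)_k,\sgn\big)(j)[3j],\]
where $T$ denotes the point of $\Conf_j$. The functions $c$ and $(x(\tau))_{\tau\in T}$ give Frobenius-equivariant maps $M_j\to N_j$. Put $w=\lfloor\min(\delta_0,\delta_2)e/10\rfloor$.

\begin{lem}\label{lem:compare}
Every map $M_j\to N_j$ is $(w-O(1))$-connected, uniformly in $j$.
\end{lem}
\begin{proof}
The locus $T\mid x$ is quasi-finite over $V$ and has dimension at most $A-2j+O(1)$. So $N_j\in D^{\geq j-O(1)}$ by (A1), and we may assume that $j\leq w$. It suffices to prove $4w$-connectedness before shifting, with coefficients in $\mb F_\ell$, and with $\Conf_j$ replaced by the ordered configuration space $S_0$. By (A5) we may work locally on $S_0$. We may also replace the support condition by the condition that $x(\tau_\alpha)\neq0$ for all $\alpha$ in a given set $I$. We must then compare this open subset of $V\times S_0$ with the smooth $S_0$-scheme
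\[Z=\Gm\times\prod_{\alpha\in I}(\wh X_{\tau_\alpha}\setminus0).\]

Put $r=\lfloor\delta_2e/2\rfloor$, and choose general points $\eta_1,\dots,\eta_r$ of $C_0$ in succession. Since $G(x)\neq0$ on $V$, the locus where $G(x)$ vanishes at every $\eta_i$ has dimension at most $A-r+O(1)$. As we work locally on $S_0$, we may assume that no $\tau_\alpha$ equals an $\eta_i$. Replace $Z$ by $Z\times\prod_i\wh X_{\eta_i}$, which has the same cohomology. Here the locus where $G$ vanishes in all the new factors has codimension $r$. By (A1), removing these two loci changes cohomology only in degrees at least $r-O(1)$.

By (A5), it remains to treat the open set where $G(\eta_i,x(\eta_i))\neq0$ for all $i$ in a non-empty set $I'$. Move one of these points to $\infty$ by an automorphism of $\mb P^1_k$, and include the value $\xi$ of $x$ there in the base. The conditions at $D$, at the $\tau_\alpha$ with $\alpha\in I$, and at the other $\eta_i$ with $i\in I'$ define a conical locally closed set $\Sigma$ of jets. The arcs above $\Sigma$ form a limit of bundles of affine spaces over
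\[Z\times\prod_{i\in I'}\big(\wh X_{\eta_i}\setminus\{G=0\}\big),\]
and the omitted factors $\wh X_{\eta_i}$ are contractible. The quantity $\dim S+\deg Q+H$ is at most $2w+r+O(1)\leq\delta_2e$. So Proposition \ref{prop:var} completes the proof.
\end{proof}

\begin{lem}\label{lem:count}
If $p$ is large in terms of $s,d,R$, then
\[\#V'(\mb F_q)=q^A\Big((1-q^{-1})\prod_{v\nmid D}\sigma_v+O(q^{-w/8})\Big).\]
\end{lem}
\begin{proof}
Write the eigenvalues of Frobenius on $H_c^{2A-i}(V'_k)$ as $q^A/\gamma$. By \cite{weil2}, we have $|\gamma|\geq q^{i/2}$. For $i<w$, neither this group nor $H^i(V'_k)$ changes when we pass to the smooth open set where $a(x)\geq\deg D$; for the second group we use (A1). So for such $i$ the $\gamma$ are the eigenvalues on $H^i(V'_k)$.

Suppose that $|\gamma|<q^{w/4}$. Then $\gamma$ occurs in the $M_j$ only in degrees below $w/2$. By Lemma \ref{lem:compare}, it has the same multiplicities in the $N_j$ in those degrees, and it does not occur in the $N_j$ in degrees from $w/2$ to $w-O(1)$. No differential in the spectral sequence of the filtration crosses this gap. Hence $q^A/\gamma$ has alternating multiplicity $m(\gamma)$ in $H_c^*(V'_k)$. By Lemma \ref{lem:series}, these eigenvalues give the main term, with an error $O(q^{A-w/8})$.

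Each remaining eigenvalue has absolute value at most $q^{A-w/4}$. Wan and Zhang \cite[Corollary 1.1.4]{wz} show that a closed subset of $\mb A^M$ defined by equations of degree at most $d'$ has total compactly supported Betti number at most $3(24d'+12)^M$. Adjoin to $V'$ the variable $c^{-1}$, and a vector $y\in k[t]^s$ of degree at most $e$ with $x\cdot y=1$. This gives a bundle of affine spaces over $V'$. It is the difference of two closed sets in $2s(e+1)+2$ variables, defined in degree at most $\max(d,E_0)$. So the number of eigenvalues is $O(B_1^e)$, where $B_1$ depends only on $s,d,R$. Since $q\geq p$, their contribution is acceptable for large $p$.
\end{proof}

We can now prove Theorem \ref{thm:equi}. A point of height $q^e$ has $q-1$ primitive representatives in $H^0(\cO(e))^s$. Sum $\#V'(\mb F_q)$ over the classes $b$ modulo $D$ which contain primitive local solutions lying over $\Omega$. This counts each point of $U(\mb K)\cap\Omega$ of height $q^e$ exactly $(q-1)^2$ times. Lemma \ref{lem:count} and \eqref{eq:A} therefore give
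\[(q-1)^2N_U(e;\Omega)=(q-1)q^{\iota e+n}\Big(\prod_v\sigma_v(\Omega_v)+O(q^{-w/8})\Big),\]
as required.

If every $\Omega_v$ meets $X(\mb K_v)$, then the product is positive, by \S7 and the formula for $\sigma_v(b)$. This proves Theorem \ref{thm:wa}. Finally, on removing the monic common factor of $x$ we have
\[\rho_U(P)=(q-1)\sum_{e+j<P}q^jN_U(e;\Omega),\]
where $\Omega$ is the whole space. Summing the geometric series gives Theorem \ref{thm:main}, with
\[\mf S=\prod_{v\neq\infty}\frac{\sigma_v}{1-q_v^{-\iota}},\qquad\mc J=\frac{q^{n}\sigma_\infty}{q^\iota-1}.\]
By homogeneity, the factor of $\mf S$ at $v$ is the density of all solutions in $\cO_v^s$. Likewise $\mc J$ is the density of solutions with $|x|_\infty<1$, in the normalisation of \cite{lee}.

\appendix
\section{\'Etale cohomology}
We use the following known facts. Schemes are quasi-compact and quasi-separated over $k$, and complexes are bounded below.

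\smallskip\noindent
(A1) \emph{Perversity} \cite[\S\S2.2, 4.1, 4.2]{bbd}. For constructible complexes on a variety, $D^{\geq0}\subseteq\pD0$. An object of $\pD a$ supported in dimension at most $r$ lies in $D^{\geq a-r}$. The condition $\pD a$ is preserved by $\pi^!$ and $\pi_*$ when $\pi$ is quasi-finite, and by $j_!$ when $j$ is an affine open immersion. Hence restriction to the zero set of one function lowers $a$ by at most $1$. Smooth pull-back of relative dimension $r$ sends $\pD a$ to $\pD{a+r}$, and the converse implication holds for smooth surjections.

\smallskip\noindent
(A2) \emph{Base change} \cite[Arcata and Th.\ finitude]{sga}. For a locally closed constructible inclusion $i$, the functors $i^!$ and $i_*$ commute with pull-back along smooth maps and along projections $Z\times_kZ'\to Z$. These functors and $\RG$ are compatible with filtered limits of schemes with affine transition maps. A bundle of affine spaces does not change the cohomology of a complex pulled back from its base.

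\smallskip\noindent
(A3) \emph{Formal neighbourhoods}. Let $A\to A'$ be a ring homomorphism, and let $I\subseteq A$ be a finitely generated ideal with $A/I^m\cong A'/I^mA'$ for all $m$. Then pull-back commutes with $i^!$ along $V(I)$, and hence along its locally closed constructible subsets. This follows on stalks from the Fujiwara--Gabber theorem \cite[Theorem 6.11]{bm}. That theorem says that for a henselian pair $(A,I)$ with $I$ finitely generated, $I$-adic completion does not change the cohomology of $\operatorname{Spec}A\setminus V(I)$ with coefficients in a torsion sheaf. It needs no Noetherian hypothesis.

\smallskip\noindent
(A4) \emph{Contraction} \cite[Lemma 6]{braden}. Let $\Gm$ act on a variety $Z$. Call a constructible complex $\cK$ invariant if its pull-backs under the action and the projection $\Gm\times Z\to Z$ are isomorphic. This property is preserved by the usual functors for equivariant maps. If the action extends to the monoid $\mb A^1$ and $\cK$ is invariant, then $\RG(Z,\cK)=\RG(0\cdot Z,\cK)$. For complexes pulled back from $0\cdot Z$, this holds on any scheme, by $\mb A^1$-invariance.

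\smallskip\noindent
(A5) \emph{Mayer--Vietoris}. A pull-back map on cohomology is $a$-connected if it is so over all intersections of members of a finite open cover. The map with supports in an intersection $Z_1\cap\dots\cap Z_i$ of closed sets is $a$-connected if the map without supports is so over the complement of $\bigcup_{\alpha\in I}Z_\alpha$ for every $I\subseteq\{1,\dots,i\}$.

\begin{lem}\label{lem:sieve}
Let $\pi:Z_1\to Z$ be a finite map of varieties, and let $j:Z'\to Z$ be the complement of its image. Let $\pi_i:Z_i\to Z$ classify ordered $i$-tuples of distinct points in a fibre. Then $\RG(Z',\cC)$ has a finite filtration with graded pieces
\[\RG(Z_i/\mf S_i,\pi_i^!\cC\otimes\sgn)[i]\qquad(i\geq0),\]
where $\mf S_i$ is the symmetric group. In particular, if $\RG(Z',\cC)\in D^{\geq a}$ and $\RG(Z_i,\pi_i^!\cC)\in D^{\geq a+i}$ for all $i\geq1$, then $\RG(Z,\cC)\in D^{\geq a}$.
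\end{lem}
\begin{proof}
Put $\mc A=\pi_*\Lambda$. On checking stalks, we see that the Koszul complex $\Lambda\to\mc A\to\bigwedge^2\mc A\to\cdots$ resolves $j_!\Lambda$. Antisymmetrisation identifies $\bigwedge^i\mc A$ with the $!$-direct image of $\sgn$ from $Z_i/\mf S_i$. Now apply $R\mathrm{Hom}(-,\cC)$. The piece with $i=0$ is the subobject $\RG(Z,\cC)$, so the last assertion follows from the Hochschild--Serre spectral sequence. The same proof works with coefficients in $\mb Q_\ell$.
\end{proof}

\section{Rational curves in characteristic zero}
In this appendix $k$ is an uncountable algebraically closed field of characteristic zero. Let $f$ be non-singular and defined over a countable algebraically closed subfield $k_0$. Let $\wh X$ be the cone $f=0$ with its vertex removed, and let $\xi\in\wh X(k)$ be generic over $k_0$. Write $P_e$ for the variety of primitive solutions $x=\xi+x_1u+\dots+x_eu^e$. Recall that $\iota\geq3$.

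\begin{prop}\label{prop:zero}
\textup{(a)} We have $a(x)\geq0$ on $P_e$, and $\dim P_e\leq\iota e$.

\textup{(b)} Fix $C$ and $N$. For large $e$, the $x\in P_e$ with $a(x)<N$ form a set of dimension less than $\iota e-C$.
\end{prop}
\begin{proof}
A rational curve through a generic point is free \cite[Theorem II.3.11]{kollar}. The bundle $T_x$ is an extension of the pulled-back tangent bundle by $\cO$, so $a(x)\geq0$. The tangent space $H^0(T_x(-1))$ then has dimension $\iota e$. This proves (a).

Suppose that (b) fails. Consider sequences of irreducible subvarieties of $P_e$, with $e\to\infty$ and dimension $\iota e-O(1)$, whose generic points have $r$ slopes tending to infinity and $n-r$ bounded slopes. Choose such a sequence with $r$ minimal. Then $r<n$, and we may assume that the least slope is a constant $a$. Minimality has the following consequence. Fix $L$ and $C'$. When $e$ is large, the generic point $x$ of any subvariety of $P_e$ of dimension at least $\iota e-C'$ has at least $r$ slopes exceeding $L$. Hence
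\begin{equation}\label{eq:h0}
h^0(T_x(-L))\leq\iota e-rL+n.
\end{equation}

\emph{Step 1: fixing the jet of a covector.} Consider pairs $(x,\omega)$, where $x$ is a primitive solution with the splitting type just chosen and with $x(0)$ arbitrary, and $\omega$ is a non-zero section of $T_x^\vee(a)$. Such an $\omega$ has no zeros. Since $\xi$ is generic, some component $\mc V$ of the variety of pairs dominates $\wh X$ and has dimension at least $\iota e-O(1)$. Take a point $(x^*,\omega^*)$ of $\mc V$ which is generic over $k_0$ and has $x^*(0)=\xi$.

A pair is a map from $\mb A^1$ to the cotangent bundle of $\wh X$. Evaluating the symplectic form on two tangent vectors of $\mc V$ gives a polynomial in $u$. Its degree is at most $a$, because $(u^{-e}x,u^{e-a}\omega)$ is regular at infinity. Choose tangent vectors $(\dot x_i,\dot\omega_i)$ at $(x^*,\omega^*)$, for $1\leq i\leq n$, such that the $\dot x_i(0)$ span the tangent space at $\xi$. The vectors $(\dot x,\dot\omega)$ orthogonal to all of these form a subspace of codimension at most $n(a+1)$. In local coordinates they satisfy $\dot\omega\cdot\dot x_i=\dot\omega_i\cdot\dot x$. On this subspace, therefore, $u^L\mid\dot x$ implies $u^L\mid\dot\omega$.

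Reduction modulo $u^L$ has rank at most $rL+O(1)$ on $H^0(T_{x^*})$. So the map $(x,\omega)\mapsto(x,\omega)\bmod u^L$ has derivative of rank at most $rL+O(1)$. By generic smoothness, its fibre through $(x^*,\omega^*)$ gives an irreducible $V^*\subseteq P_e$ with
\[\dim V^*\geq\iota e-rL-C_1,\]
where $C_1$ is independent of $L$ and $e$.

Choose homogeneous polynomial vector fields $\theta_1,\dots,\theta_M$, with coefficients of a common degree $\beta+1$, which span every tangent space of $\wh X$. Record $\omega$ by the vector $w$ of polynomials $w_i=\omega(\theta_i(x))$, which have degree at most $\beta e+a$. The vectors arising from covectors are those which satisfy every homogeneous relation among the $\theta_i$, evaluated at $x$. Let $w^*$ correspond to $\omega^*$. Put $C_2=C_1+n+1$, fix $L>a+\beta C_2$, and then take $e$ large.

\emph{Step 2: removing common zeros.} Let $V_0$ be the closure, in affine space, of the set of pairs $(\lambda,x(\lambda u))$ with $\lambda\neq0$ and $x\in V^*$. It is stable under $\mu\cdot(\lambda,x(u))=(\mu\lambda,x(\mu u))$, and this action has positive weights. At every point of $V_0$ we have $x(u)\equiv x^*(\lambda u)\pmod{u^L}$. There is also a non-zero pair $(c,w)$ such that $\deg w\leq\beta e+a$, the vector $w$ satisfies the above relations, and
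\begin{equation}\label{eq:w}
w(u)\equiv c\,w^*(\lambda u)\pmod{u^L}.
\end{equation}
Indeed, both conditions are closed.

Let $V\subseteq V_0$ be irreducible of codimension at most $C_2+1$. Write $x=hx'$ at its generic point, where $x$ has content $j$, $h(0)=1$ and $x'\in P_{e-j}$. By (a), $j$ is bounded independently of $e$, and the $x'$ move in a family of dimension $\iota(e-j)-O(1)$. Once $\lambda$ and $h$ are fixed, so is $x'$ modulo $u^L$. By \eqref{eq:h0} and $\iota\geq3$,
\begin{equation}\label{eq:drop}
\dim V\leq1+j+\iota(e-j)-rL+n\leq\iota e-rL-2j+n+1.
\end{equation}
Starting from $V_0$, pass as long as possible to a component of codimension one of the locus where the content exceeds its generic value. These components are stable under the action. After $i$ steps we have $j\geq i$, while \eqref{eq:drop} gives $2j\leq i+C_2$. So the process stops at a variety $V$ with $j\leq C_2$. The open set $V^\circ\subseteq V$ on which the content equals $j$ has complement of codimension at least two.

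\emph{Step 3: a weight argument.} On $V^\circ$ the factors $h$ and $x'$ are regular, and $w$ is a section of $T_{x'}^\vee(a+\beta j)$. By (a), a non-zero section of this bundle vanishes to order at most $a+\beta j<L$ at any point. So we may take $c=1$ in \eqref{eq:w}, and then $w$ is unique. It is therefore regular on $V^\circ$, and the action of $\mu$ replaces $w(u)$ by $w(\mu u)$.

Put $e'=e-j$ and $a'=a+\beta j$, and consider the exact sequence
\[0\to\cO(a'-de')^R\to\cO(a'-e')^s\to T_{x'}^\vee(a')\to0.\]
The image of $w$ in $H^1(\cO(a'-de'))^R$ is represented uniquely by a \v Cech cocycle $\sum\alpha_iu^{-i}$, where $0<i<de'-a'$. The $\alpha_i$ are regular on $V^\circ$, so they extend to the normalisation of $V$. They have weight $-i<0$, whereas the coordinate ring of the normalisation has no negative weights. Hence they vanish. So $w$ lifts to $H^0(\cO(a'-e'))^s$, which is zero for large $e$. This contradicts $w(0)=w^*(0)\neq0$.
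\end{proof}

\end{document}
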